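\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,natbib,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ind}{\mathbb I}
\allowdisplaybreaks

\begin{document}

\title{Exact risk of multivariate isotonic least squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Least squares is the standard estimator of a monotone regression function, but with many covariates even the order of its global risk at a smooth, strictly increasing function has been unknown. We determine this risk under a uniform random design on $[0,1]^d$. For $d\ge5$ it is asymptotic to $Cn^{-3/(2d)}$, where $C$ is an explicit integral over the faces of the cube times a factor depending only on $d$ and the error distribution. For $d=4$ it is $n^{-3/8+o(1)}$. For $d\ge5$ we also show that the estimation error is asymptotically nonrandom. It lives in a boundary layer of width $n^{-1/(2d)}$, where it follows an explicit profile. As a consequence, for $d\ge7$ least squares misses the Lipschitz rate $n^{-2/(d+2)}$ by a power of $n$, even when the regression function is linear.
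\end{abstract}

\maketitle

\section{Introduction}

Monotonicity can often be justified on substantive grounds when a parametric form cannot. Isotonic least squares exploits this restriction without any tuning parameter, and it has been studied since \citet{Brunk55}. With one covariate its behavior is well understood. At a smooth and strictly increasing function the risk is of order $n^{-2/3}$, and the leading constant is known \citep{Zhang02,Durot07}.

Much less is known with $d\ge3$ covariates. \citet{HWCS19} show that, up to logarithmic factors, the risk is $n^{-1/d}$ in the worst case and $n^{-2/d}$ at constant functions. At a smooth, strictly increasing function their bounds give only the worst-case order. \citet[Section 1.1]{HZ20} observe that piecewise constancy is the only global structure to which least squares is known to adapt, and they consider a limit theory for it unlikely, because the class of upper sets is too large for the partial sum process to be tight. As far as we are aware, the order of the global risk is not available in the literature even for $f_0(x)=x_1+\dots+x_d$.

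This paper determines that order for every $d\ge4$, together with the leading constant for every $d\ge5$. In the latter case we prove that the risk $R_n$ satisfies
\begin{equation}\label{eq:main}
\lim_{n\to\infty}n^{3/(2d)}R_n
=\kappa_d\,c_*^{3/2}\sum_{k=1}^d\int_{\{x_k\in\{0,1\}\}}
\frac{(\partial_1f_0\cdots\partial_df_0)^{3/(2d)}}{\partial_kf_0}\,dS,
\end{equation}
where $\kappa_d$ is an explicit one-dimensional integral and $c_*$ depends only on $d$ and the error distribution. The idea is that the noise fitted by a monotone function obeys a law of large numbers. It acts as a deterministic reward proportional to the geometric mean of the partial derivatives. Least squares collects this reward by becoming too steep near the faces of the cube.

Three features distinguish the result from the univariate theory. First, the leading term comes entirely from the boundary. Second, it is pure bias, and we identify the bias function. Third, there is no invariance principle: the variance of the errors does not determine $c_*$.

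The paper belongs to the literature on multivariate isotonic regression. The closest work is \citet{HWCS19}, which extends the bivariate analysis of \citet{CGS18}. Block estimators, which replace upper and lower sets by rectangles, are studied by \citet{FLN20}, \citet{DZ20}, and \citet{HZ20}. In one dimension, spiking at the boundary is a familiar feature of monotone estimators \citep{WS93}, but it does not affect the leading term of the regression risk. Suboptimality of least squares under convexity or Lipschitz constraints is studied by \citet{KGGS24} and in the recent preprint \emph{Risk and bias of least squares in convex and Lipschitz regression} (arXiv:2612.35456). Our proof uses several known ideas. We study the estimator through the value of its criterion, in the spirit of \citet{Chatterjee14}. The scaling argument that produces the geometric mean goes back to work on increasing subsequences \citep{Hammersley72,DZ95}. Rearranging surfaces by maxima and minima is standard for random surfaces \citep{Sheffield05}. Finally, we balance the cost of bending a surface against the noise it can gain, as \citet{DEP25} do for surfaces with a quadratic elastic energy. Our model has no such energy built in, and deriving one is a main step.

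Section~\ref{sec:prelim} describes the model and an auxiliary Poisson problem. Section~\ref{sec:interior} gives a rate of convergence for that problem, which controls the interior of the cube. Section~\ref{sec:layer} treats the boundary layer, Section~\ref{sec:risk} derives the risk, and Section~\ref{sec:conclusion} lists what remains open. All proofs are in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Isotonic least squares}

We order $\R^d$ coordinatewise and call a function monotone if it is nondecreasing in each coordinate. An upper set is a set with a monotone indicator. We observe $Y_i=f_0(X_i)+\xi_i$ for $i=1,\dots,n$.

\begin{assumption}[Sampling]\label{as:1}
The $X_i$ are independent and uniform on $[0,1]^d$. The errors $\xi_i$ are i.i.d., independent of the design, and sub-Gaussian with mean zero and positive variance.
\end{assumption}

\begin{assumption}[Strict monotonicity]\label{as:2}
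$f_0\in C^3([0,1]^d)$, and $\partial_kf_0>0$ on $[0,1]^d$ for every $k$.
\end{assumption}

Write $\|g\|_n^2=n^{-1}\sum_ig(X_i)^2$. The least squares estimator $\hat f$ maximizes
\[
\Phi_n(g)=\frac2n\sum_{i=1}^n\xi_i\,(g-f_0)(X_i)-\|g-f_0\|_n^2
\]
over monotone $g$, and its risk is $R_n=\E\|\hat f-f_0\|_n^2$. Since $\hat f$ is a projection onto a convex set, every monotone $g$ satisfies
\begin{equation}\label{eq:proj}
\|\hat f-g\|_n^2\le\Phi_n(\hat f)-\Phi_n(g).
\end{equation}
It is therefore enough to find a function $g$ of known shape whose criterion is nearly maximal.

\subsection{Monotone rules and surface tension}

Let $\omega$ be a locally finite set of points $x\in\R^d$ with real marks $\xi_x$. In expectations, $\omega$ is a Poisson process of unit intensity with independent marks distributed as $\xi_1$. For a function $u(x,\omega)$ and $a\in\R^d$, put $u^a(x,\omega)=u(x-a,\omega-a)$. Let $\one=(1,\dots,1)$.

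\begin{definition}
A \emph{rule} is a bounded measurable function $u(x,\omega)$. It is \emph{stationary with slope} $\nu\in(0,\infty)^d$ if $u^a=u$ for all $a$ and $x\mapsto\nu\cdot x+u(x,\omega)$ is monotone for all $\omega$. Its \emph{gain} is
\[
\gamma(u)=\E\sum_{x\in\omega\cap[0,1]^d}\xi_xu(x,\omega).
\]
Let $S(h)$ be the supremum of $\gamma(u)$ over stationary rules with slope $\one$ and $|u|\le h$. Put $c_*=\sup_hS(h)$.
\end{definition}

Let $\bar\nu=(\nu_1\cdots\nu_d)^{1/d}$. The map $\mathsf T=\operatorname{diag}(\nu_k/\bar\nu)$ preserves both the order and the Poisson law. Hence $u\mapsto\bar\nu\,u(\mathsf Tx,\mathsf T\omega)$ is a bijection from stationary rules with slope $\one$ to those with slope $\nu$, and it multiplies gains by $\bar\nu$. The supremum of the gains at slope $\nu$ is therefore
\[
\sigma(\nu)=c_*(\nu_1\cdots\nu_d)^{1/d}.
\]
We call $\sigma$ the surface tension.

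\section{Interior approximation}\label{sec:interior}

The quantity $\Delta(h)=c_*-S(h)$ is the gain lost by keeping a monotone function within distance $h$ of a linear one. The next proposition shows that this loss decays quickly.

\begin{proposition}\label{prop:tension}
Let $d\ge3$, and let the errors be as in Assumption~\ref{as:1}. Then $0<c_*<\infty$, and $\Delta(h)=O(h^{2-d+t})$ as $h\to\infty$ for every $t>0$.
\end{proposition}

\begin{remark}
Counting all Lipschitz surfaces gives only the exponent $1-d/2$, which would suffice below only for $d\ge7$. The proof doubles this exponent by using the strict concavity of $\sigma$ across directions. Each bend of a level surface has a cost, so a nearly optimal surface has few bends and belongs to a much smaller class.
\end{remark}

\section{Boundary layer}\label{sec:layer}

Define the rescaled distance to the faces orthogonal to the $k$th axis, and a boundary integral, by
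\[
s_k(x)=n^{1/(2d)}\min(x_k,1-x_k)\frac{\partial_kf_0(x)}{\sigma(\nabla f_0(x))^{1/2}},
\qquad
I=\sum_{k=1}^d\int_{\{x_k\in\{0,1\}\}}\frac{\sigma(\nabla f_0)^{3/2}}{\partial_kf_0}\,dS.
\]
A profile $U:(0,\infty)\to[0,\infty)$ generates the bias function
\[
b_U(x)=n^{-1/(2d)}\sigma(\nabla f_0(x))^{1/2}\sum_{k=1}^d\operatorname{sgn}(x_k-\tfrac12)\,U(s_k(x)).
\]
Put $W(q)=\frac2d\{q+(d-1)q^{-1/(d-1)}-d\}$ for $0<q\le1$, and
\[
\mathcal P(U)=\int_0^\infty\bigl[2\{(1-U')^{1/d}-1\}-U^2\bigr]\,ds,
\qquad
\mathcal D(q)=\int_0^\infty\bigl[W(q)+(q'/d)^2\bigr]\,ds.
\]
Call $U$ \emph{admissible} if it is smooth and nonincreasing on $[0,\infty)$ and vanishes for large $s$. Call $q$ admissible if it is smooth and nondecreasing on $[0,\infty)$, with $q(0)=0$, $q'(0)>0$, and $q(s)=1$ for large $s$.

\begin{proposition}\label{prop:value}
Let $d\ge4$ and let Assumptions \ref{as:1} and \ref{as:2} hold. Fix $0<\tau<1/(20d)$, and put
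\[
A_n=2n^{-1/d}\int_{[0,1]^d}\sigma(\nabla f_0),\qquad r_n=n^{-(d+2)/(4d)+4\tau}.
\]
\begin{description}
\item[(i)] For every admissible $U$ there are data-dependent monotone functions $g_n$ such that $\sup|g_n-f_0-b_U|$ is bounded by a nonrandom sequence of order $o(n^{-3/(4d)})$, and
\[
\E\Phi_n(g_n)\ge A_n+\{\mathcal P(U)I-o(1)\}n^{-3/(2d)}-O(r_n).
\]
\item[(ii)] For every admissible $q$,
\[
\E\Phi_n(\hat f)\le A_n+\{\mathcal D(q)I+o(1)\}n^{-3/(2d)}+O(r_n).
\]
\end{description}
\end{proposition}

The two bounds meet at the following profiles. Let $q_*:[0,\infty)\to[0,1)$ be the inverse of the function $q\mapsto d^{-1}\int_0^qW^{-1/2}$, and put
\[
U_*=\frac{q_*'}{d}=\sqrt{W(q_*)},\qquad
\kappa_d=\int_0^\infty U_*^2\,ds=\frac1d\int_0^1\sqrt{W(q)}\,dq.
\]
The function $U_*$ is positive and decreasing. It is of order $s^{-1/(2d-1)}$ near zero and decays exponentially at infinity.

\section{Risk of least squares}\label{sec:risk}

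The remainder $r_n$ is $o(n^{-3/(2d)})$ when $d\ge5$. This leads to the main result.

\begin{proposition}\label{prop:risk}
Let Assumptions \ref{as:1} and \ref{as:2} hold.
\begin{description}
\item[(i)] If $d\ge5$, then
\[
\E\|\hat f-f_0-b_{U_*}\|_n^2=o(n^{-3/(2d)})
\qquad\text{and}\qquad
n^{3/(2d)}R_n\to\kappa_dI.
\]
\item[(ii)] If $d=4$, then $R_n=n^{-3/8+o(1)}$.
\end{description}
\end{proposition}

Part (i) is \eqref{eq:main}. It shows that least squares overshoots near the upper faces and undershoots near the lower faces, by a nonrandom amount of order $n^{-1/(2d)}$.

\begin{example}[Linear regression function]
For $f_0(x)=x_1+\dots+x_d$ and $d\ge5$, we have $R_n\sim2d\,\kappa_dc_*^{3/2}n^{-3/(2d)}$. Local averaging attains the risk $n^{-2/(d+2)}$ uniformly over Lipschitz functions \citep{Stone82}. Thus, at this $f_0$ and at every other function satisfying Assumption~\ref{as:2}, least squares is polynomially faster than the Lipschitz rate for $d=4,5$, of the same order for $d=6$, and polynomially slower for $d\ge7$.\hfill\qed
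\end{example}

\begin{example}[Sparse errors]
Replace $\xi_i$ by $p^{-1/2}B_i\xi_i$, where the $B_i$ are independent Bernoulli$(p)$ variables. The variance is unchanged. Points with zero mark contribute no gain and can be averaged out of any rule. Rescaling space by $p^{1/d}$ then shows that $c_*$ is multiplied by $p^{1/2-1/d}$. The limit in \eqref{eq:main} can therefore be made arbitrarily small at a fixed error variance.\hfill\qed
\end{example}

\section{Conclusion}\label{sec:conclusion}

At smooth, strictly increasing functions, the risk of isotonic least squares has exponent $3/(2d)$ in every dimension $d\ge4$. For $d\ge5$ we have also found the leading constant and the limiting shape of the error. In dimension four our remainder is too large to identify the constant, and we make no claim about the risk for $d\le3$. We have no closed form for $c_*$. Lattice designs are not covered, since they lack the scaling symmetry that determines $\sigma$.

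\appendix

\section{General bounds for monotone functions}\label{sec:general}

In the appendices we rescale the design to unit density. Put
\[
L=n^{1/d},\qquad\varepsilon=1/L,\qquad\ell=\sqrt L,\qquad\Omega=[0,L]^d,\qquad f(x)=f_0(\varepsilon x).
\]
We regard $X_i$ as points of $\Omega$, and $\hat f$, $s_k$, $b_U$ as functions on $\Omega$. Let $\hat u=\hat f-f$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to unnormalized sums over design points, and a subscript restricts the sum to a set. Thus $n\Phi_n(g)=2\langle\xi,g-f\rangle-\|g-f\|^2$, and the target order is $n\varepsilon^{3/2}=L^{d-1}/\ell$. We extend $\hat f$ from the design points to a monotone step function on $\Omega$ with rational breakpoints and the same range. Maximizers are understood to be measurable selections.

The constants $c,C>0$ do not depend on $n$ or $h$, which are taken large. We write $A\lessapprox B$ for $A\le C(\log n)^CB$. Boxes are axis-parallel. We will use the following \emph{Poissonization} bound. For a class of functions on $\Omega$ bounded by $b$, the quantity $\E\sup_u\langle\xi,u\rangle$ changes by at most $Cb\sqrt n$ when the sample is replaced by $\omega\cap\Omega$. Indeed, the two samples can be coupled to differ in at most $\sqrt n$ points on average.

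\begin{lemma}\label{lem:box}
Let $A$ be a closed box with upper faces $A_k^+$ and lower faces $A_k^-$. Let $G$ be a rule that is monotone on $A$, with $G\le\overline g$ on each $A_k^+$ and $G\ge\underline g$ on each $A_k^-$, where $\overline g,\underline g$ are bounded and nonrandom. Put $m_k=\int_{A_k^+}\overline g-\int_{A_k^-}\underline g$. If $c_*<\infty$, then
\[
\E\sum_{x\in\omega\cap A}\xi_xG(x,\omega)\le\sigma(m)\le J\cdot m
\]
for every $J\in[0,\infty)^d$ with $J_1\cdots J_d=(c_*/d)^d$.
\end{lemma}

Part (i) of the next lemma is a maximal inequality of the type used by \citet{HWCS19}.

\begin{lemma}\label{lem:crude}
Let $d\ge3$ and let Assumptions \ref{as:1} and \ref{as:2} hold. With probability at least $1-n^{-10}$, the following statements hold simultaneously.
\begin{description}
\item[(i)] Every box $B\subseteq\Omega$ contains $|B|+O(\sqrt{|B|\log n}+\log n)$ design points. If $g$ is monotone with $|g|\le b$ at these points, then $|\langle\xi,g\rangle_B|\lessapprox b(|B|\vee1)^{1-1/d}$.
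\item[(ii)] At every design point $x$, we have $|\hat u(x)|\lessapprox\{1\vee\prod_k\min(\ell,x_k,L-x_k)\}^{-1/d}$.
\item[(iii)] Let $1/\ell\le\theta\le1$, and let $\Gamma$ be the part of $\Omega$ within distance $\theta\ell$ of $\partial\Omega$, or of one face. If $g$ is monotone on $\Gamma$ and $|g-f|\le|\hat u|$ there, then $|\langle\xi,g-f\rangle_\Gamma|\lessapprox\theta^{1-2/d}n\varepsilon^{3/2}$.
\end{description}
\end{lemma}

Since $|\hat u|\le C+\max_i|\xi_i|$ always holds, events of probability $O(n^{-10})$ contribute $O(1)$ to the expectations below. We ignore them.

\section{Proofs}

\begin{proof}[Proof of Lemma \ref{lem:box}]
Let $u=G\,\ind_A$ and $\bar u=\int_{\R^d}u^a\,da$. The rule $\bar u$ is invariant under translations, and its gain is the left side of the claim. Consider an increasing segment of length $t$ in direction $k$. Along it, $u$ is nondecreasing inside $A$, jumps by at least $\underline g$ on entering $A$, and jumps by at least $-\overline g$ on leaving. Integrating over $a$ shows that the increment of $\bar u$ is at least $-tm_k$. Here $m_k\ge0$ because $G$ is monotone. Hence $\bar u$ is stationary with slope $m+t'\one$ for every $t'>0$, and $\gamma(\bar u)\le\sigma(m)$. The second inequality is the arithmetic--geometric mean inequality.
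\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
\textit{Proof of part (i)}. The counts follow from Bernstein's inequality, after approximating $B$ from both sides by boxes with corners in $n^{-2}\mathbb Z^d$. Boxes cut out at most $(n+1)^{2d}$ subsets of the design. We may therefore also assume that $\max_i|\xi_i|\lessapprox1$ and that $|\langle\xi,1\rangle_B|\lessapprox(|B|\vee1)^{1/2}$ for all $B$.

By integration over level sets, it suffices to treat the indicator of an upper set $V$. Split $B$ into $2^{jd}$ congruent half-open boxes. On each diagonal at most one of them meets both $V$ and its complement, so there are at most $d2^{j(d-1)}$ such undecided boxes. Let $j_0\ge0$ be minimal with $|B|\le2^{j_0d}$. If $B$ is itself undecided, then $V\cap B$ is a disjoint union of children of undecided boxes and a subset of the undecided boxes at level $j_0$. Hence
\[
|\langle\xi,1\rangle_{V\cap B}|\lessapprox\sum_{j\le j_0}2^{j(d-1)}2^{(j_0-j)d/2}\le C2^{j_0(d-1)}\le C(|B|\vee1)^{1-1/d}.
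\]

\textit{Proof of part (ii)}. Let $x'_k=\min(x_k+\ell,L)$, and let $\mathcal N$ be the set of design points $X_j\le x'$ with $\hat f(X_j)\ge\hat f(x)$. Lowering $\hat f$ slightly on $\mathcal N$ preserves monotonicity, so $\sum_{\mathcal N}(Y_j-\hat f(X_j))\ge0$. With $N=\#\mathcal N$, this gives
\[
\hat u(x)\le C\varepsilon\ell+N^{-1}\langle\xi,1\rangle_{\mathcal N}.
\]
If $X_j\in\mathcal N$, then all design points of $[X_j,x']$ belong to $\mathcal N$, so $|[X_j,x']|\lessapprox N$ by (i).

Partition $[0,x']$ into $O(\log^dn)$ boxes according to the dyadic size of the distance from $x'$ in each coordinate, merging all distances below $1/n$. A box that meets $\mathcal N$ at $X_j$ has volume at most $|[X_j,x']|\vee1$, and within it $\mathcal N$ is cut out by an upper set. Part (i) gives $\langle\xi,1\rangle_{\mathcal N}\lessapprox N^{1-1/d}$. The upper bound follows from $|[x,x']|\lessapprox N$ and $\varepsilon\ell=1/\ell$. The lower bound is symmetric.

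\textit{Proof of part (iii)}. Partition $[0,L]$ into $O(\log n)$ intervals within distance $\ell$ of the endpoints and $O(L/\ell)$ others, with cuts at $\theta\ell$ and $L-\theta\ell$. Do this so that the two extreme intervals have length $1/n$, and every other length is at most both $\ell$ and the distance to $\{0,L\}$. Then $\Gamma$ is a union of $\lessapprox(L/\ell)^{d-1}$ product boxes $B$, each with $|B|\le\theta\ell^d$. By (ii), at the design points of $B$ both $g$ and $f$ are within $\lessapprox(|B|\vee1)^{-1/d}$ of one constant. By (i), each box contributes $\lessapprox(\theta\ell^d)^{1-2/d}$. Summing proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tension}]
Let $z(x)=x_1+\dots+x_d$, $H=\{z=0\}$, and $D=d-1$. Let $\pi$ be the orthogonal projection onto $H$, and normalize area on $H$ so that $dx=d(\pi x)\,dz$. Cubes, lattices, and $|\cdot|_\infty$ in $H$ refer to an orthonormal basis $e_1,\dots,e_D$. A \emph{field} is a function $G(x,\omega)$, monotone in $x$, such that for some $\zeta\in H$ the difference $G-z-\zeta\cdot x$ is a rule invariant under translations along $\one$. We call $G$ periodic if this rule is also invariant under a lattice in $H$. Averaging its translates over a period then gives a stationary rule with slope $\one+\zeta$.

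\textit{Step 1 (Level surfaces)}. Let $\Lambda\subset H$ be a cube of side $T=h^{d+2}$. Put $\beta(y)=\min\{h,c\operatorname{dist}(y,H\setminus\Lambda)\}$, with $c$ so small that $z\pm\beta\circ\pi$ are monotone. Let $\mathcal S$ be the set of functions $\psi$ on $H$ such that $|\psi|\le\beta$ and $z-\psi\circ\pi$ is monotone. These functions are uniformly Lipschitz. Define
\[
u_\psi=\ind\{z>\psi\circ\pi\}-\ind\{z>0\},\qquad Z(\psi)=\sum_{x\in\omega}\xi_xu_\psi(x),
\]
and let $\psi^*$ maximize $Z$ over $\mathcal S$.

Let $u$ be stationary with slope $\one$ and $|u|\le h$. Stationarity and the identity $u=\int(\ind\{t+u>0\}-\ind\{t>0\})\,dt$ give
\[
\E\sum_{x\in\omega:\,\pi x\in\Lambda}\xi_x\bigl(\ind\{z+u>0\}-\ind\{z>0\}\bigr)=|\Lambda|\gamma(u).
\]
Truncating $u$ at $\pm\beta\circ\pi$ preserves monotonicity of $z+u$, and it changes the sum only on a fixed set of volume at most $Ch^2T^{D-1}$. After truncation, $\{z+u>0\}$ contains the same points of $\omega$ as $\{z>\psi\circ\pi\}$ for some $\psi\in\mathcal S$. To obtain $\psi$, move the selected points of the slab $\{\pi x\in\Lambda,|z|\le h\}$ slightly in direction $-\one$, take the boundary of the union of their upper orthants, and truncate its height at $\pm\beta$. Therefore
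\begin{equation}\label{eq:B1}
\E Z(\psi^*)\ge|\Lambda|\{S(h)-Ch^{-d}\}.
\end{equation}

Next fix a nonrandom $v:\Lambda\to[-2h,2h]$ and $1\le w\le h$. Whenever the following class is nonempty, put
\[
F(v,w)=\max\{Z(\psi):\psi\in\mathcal S,\ |\psi-v|\le w\text{ on }\Lambda\},\qquad M(v,w)=\E F(v,w)/|\Lambda|.
\]
Let $\psi=\psi(\cdot,\omega)$ be a maximizer, and define
\[
G_v=z+\int_\R\sum_{a\in T\mathbb Z^D}u_\psi^{\,a+t\one/d}\,dt.
\]
For each $t$, the function $\ind\{z>t\}+\sum_au_\psi^{\,a+t\one/d}$ is monotone, because $\psi$ vanishes on $\partial\Lambda$. Hence $G_v$ is a periodic field. With $v$ extended periodically,
\[
|G_v-z|\le h,\qquad|G_v-z+v\circ\pi|\le w.
\]
The averaged rule has gain $M(v,w)$ and is within $w$ of a constant. Constants have zero gain, so
\begin{equation}\label{eq:B2}
M(v,w)\le S(w).
\end{equation}

\textit{Step 2 (Coding and concentration)}. Let $K=h^\alpha$ with $0<\alpha\le1/7$. Call a dyadic subcube $Q$ of $\Lambda$ \emph{$K$-rough} for a function if its side is at least $h/K$ and the mean on one of its children differs from the mean on $Q$ by at least $h/K$. Let $N_K(\cdot)$ count these cubes.

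For $\psi\in\mathcal S$, record its rough cubes, and record its means on $\Lambda$ and on the children of rough cubes, rounded to integers. Let $v_K(\psi)$ take at $y$ the recorded mean of the smallest recorded cube containing $y$. There are $O(\log h)$ scales and $\psi$ is Lipschitz, so
\[
|\psi-v_K(\psi)|\le w_K:=C(h/K)\log h.
\]
At most $h^{C(j+1)}$ records have $j$ rough cubes. Give each of them the weight $\mathcal H=C'(j+1)\log h$, with $C'$ chosen so that $\sum e^{-\mathcal H}\le1$.

Split the slab into $O(h|\Lambda|)$ cells of volume at most one. Changing the contents of a cell changes $F(v,w)$ by at most the sum of the absolute marks removed and added. These sums have uniformly bounded exponential moments. Revealing the cells one at a time, the martingale bound gives
\[
\E\exp\{\lambda(F-\E F)\}\le\exp(C\lambda^2h|\Lambda|),\qquad0\le\lambda\le1.
\]
Multiply by $e^{-\mathcal H}$, sum over records, and apply Jensen's inequality to the term for the record of $\psi^*$. This yields
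\[
\E Z(\psi^*)\le|\Lambda|\,\E M(v_K(\psi^*),w_K)+\E\mathcal H/\lambda+C\lambda h|\Lambda|.
\]
Since $N_K\le C|\Lambda|(K/h)^D$, we may take $\lambda^2=\E\mathcal H/(h|\Lambda|)\le1$. By \eqref{eq:B1} and \eqref{eq:B2},
\begin{equation}\label{eq:B3}
S(w_K)\ge\E M(v_K(\psi^*),w_K)\ge S(h)-E_K,
\end{equation}
where
\[
E_K=C\Bigl(\frac{h\log h\,\{1+\E N_K(\psi^*)\}}{|\Lambda|}\Bigr)^{1/2}+Ch^{-d}.
\]

Call $p>0$ \emph{attainable} if for every $t>0$ there is $\alpha\le t$ such that $E_{h^\alpha}=O(h^{-p+t})$. The trivial bound on $N_K$ shows that $(D-1)/2$ is attainable. Since $w_K\le h/2$, summing \eqref{eq:B3} along a dyadic sequence shows that $c_*<\infty$, and that
\begin{equation}\label{eq:B4}
\Delta(h)=O(h^{-p+t})\quad\text{for every attainable $p$ and every $t>0$.}
\end{equation}
Moreover $c_*>0$, by Lemma~\ref{lem:box} with $A=[0,1]^d$ and $G=\operatorname{sgn}(\sum_{x\in\omega\cap A}\xi_x)$.

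\textit{Step 3 (A local cost)}. For a large $B_0$, consider the points of $\omega$ in a cube of side $T_0=B_0^2$ in $\R^d$. Maximize $\sum\xi_xu_x$ subject to $|u_x|\le B_0$ and monotonicity of $z+u$ on these points. A solution extends to the cube under the same constraints. By Lemma~\ref{lem:box}, the expected value is at most $c_*T_0^d(1+2/B_0)$. By linear programming duality, the value equals
\[
\min_{j\ge0}\Bigl\{\sum_{x\le x'}j_{xx'}\,z(x'-x)+B_0\sum_x|\chi_x|\Bigr\},
\qquad\chi_x=\xi_x+\sum_{x'\le x}j_{x'x}-\sum_{x'\ge x}j_{xx'}.
\]
Choose the minimizer of least Euclidean norm. It is equivariant under permutations of the coordinates, so $\E\sum j_{xx'}(x'-x)=\bar c\,T_0^d\one/d$ for some $\bar c\le c_*(1+2/B_0)$. Also $\E\sum|\chi_x|\le CT_0^d/B_0$. Every function $G=\nu\cdot x+u$ satisfies
\begin{equation}\label{eq:B5}
\sum j_{xx'}\{G(x')-G(x)\}=\nu\cdot\sum j_{xx'}(x'-x)+\sum(\chi_x-\xi_x)u(x).
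\end{equation}

Tile $\R^d$ by such cubes, with an independent uniform shift. Cut each segment from $x$ to $x'$ into $\lceil|x'-x|\rceil$ equal pieces, each with weight $j_{xx'}$. For a field $G$ and $Q\subseteq H$, let $\mu_G(Q)$ be the expected weighted sum of the increments of $G$ over the pieces whose lower end satisfies $\pi x\in Q$ and $0\le z(x)<1$. The measure $\mu_G$ has three properties.
\begin{itemize}
\item[(a)] It is nonnegative, is linear under averaging of fields, ignores added constants, and satisfies $\mu_{G^a}(Q)=\mu_G(Q-a)$ for $a\in H$.
\item[(b)] If, over the unit neighborhood of $Q$, the field $G$ is built from $G_1,\dots,G_m$ by maxima and minima, then $\mu_G(Q)\le\sum_i\mu_{G_i}(Q)$. Indeed, each increment of $G$ is at most the largest increment of the $G_i$.
\item[(c)] If $B_0$ is large enough in terms of $h$, then every field with period cube $Q$ and averaged rule $|u|\le h$ satisfies
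\[
\bigl|\mu_G(Q)/|Q|-\{c_*-\gamma(u)\}\bigr|\le h^{-d}.
\]
\end{itemize}
To see (c), use (a) and \eqref{eq:B5} to get $\mu_G(Q)/|Q|=\bar c-\gamma(u)+O(\sup|u|/B_0)$. This is nonnegative for every stationary rule with slope $\one$, which forces $\bar c\to c_*$ as $B_0\to\infty$.

Put $\tilde\Delta(w)=\Delta(w)+h^{-d}$. For $\zeta\in H$ with $|\zeta|\le1/2$,
\begin{equation}\label{eq:B6}
c|\zeta|^2\le c_*-\sigma(\one+\zeta)\le C|\zeta|^2.
\end{equation}
Rescale a nearly optimal rule for $S(w)$, where $w\le h$, to slope $\one+\zeta$. By (c), this gives a \emph{reference field} $R_\zeta$ with $|R_\zeta-z-\zeta\cdot x|\le w$, whose measure $\mu_{R_\zeta}$ has constant density at most $C\{|\zeta|^2+\tilde\Delta(w)\}$.

\textit{Step 4 (The cost of a tilted patch)}. Let $Q\subset H$ be a cube of side $r$, let $\zeta\in H$ with $|\zeta|\le1/4$, and let $1\le w\le\min(h,c_0|\zeta|r)$ for a small constant $c_0$. Suppose that, over the concentric cube $2Q$, a field $G$ is within $w$ of $P=z+\zeta\cdot x$ plus a constant. We claim that
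\begin{equation}\label{eq:B7}
\mu_G(3Q)\ge\{c|\zeta|^2-C\tilde\Delta(w)\}|Q|.
\end{equation}
We may center $Q$ at the origin and take the constant to be zero. Let
\[
B=\min_{i\le D,\,\pm}R_{\zeta\pm|\zeta|e_i}+|\zeta|r/2+2w,
\]
so that $B-P-|\zeta|(r/2-|\pi x|_\infty)\in[w,3w]$. Then $\min(G,B)$ equals $G$ over $Q$, is at most $P+w$ everywhere, and is at most $P-w$ where $|\pi x|_\infty\ge r/2+4w/|\zeta|$. Hence
\[
\tilde G=\max_{a\in r\mathbb Z^D}\{\min(G,B)^a+\zeta\cdot a\}
\]
is a periodic field within $w$ of $P$. By (c) and \eqref{eq:B6}, $\mu_{\tilde G}(Q)\ge(c|\zeta|^2-h^{-d})|Q|$.

Near $Q$ only $3^D$ terms of the maximum matter, and $\tilde G=G$ over the part of $Q$ farther than $4w/|\zeta|$ from $\partial Q$. Apply (b) on the inner collar of width $4w/|\zeta|+1\le5c_0r$. This gives
\[
\mu_{\tilde G}(Q)\le\mu_G(3Q)+Cc_0\{|\zeta|^2+\tilde\Delta(w)\}|Q|,
\]
and \eqref{eq:B7} follows for small $c_0$.

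\textit{Step 5 (Counting rough cubes)}. We claim that, for $K$ larger than a constant and $1\le w\le h/K^6$,
\begin{equation}\label{eq:B8}
N_K(v)\le CK^{5D}h^{-D}(\log h)\,|\Lambda|\,\{c_*-M(v,w)+\tilde\Delta(w)\}.
\end{equation}
Let $Q$ be $K$-rough for $v$, with side $\rho\ge h/K$. Let $\phi$ be a smooth mollifier on $H$ of radius $c\rho/K$, and put $v_1=v*\phi$. For small $c$, the means on $Q$ and on its children change by at most $h/(4K)$. Hence, for some $y_0\in Q$ and some constant $c_1\le1/4$,
\[
|\nabla v_1(y_0)|\ge\zeta_0:=\frac{c_1h}{K\rho},
\qquad\text{while}\qquad
\sup|\nabla^2v_1|\le\frac{CK^2h}{\rho^2}.
\]
Put $\theta=\zeta_0/|\nabla v_1(y_0)|$ and $G=\theta\int\phi(a)G_v^a\,da+(1-\theta)R_0$. This field is within $w$ of $z-\theta v_1\circ\pi$.

Let $Q'$ be the cube of side $r=\rho/K^4$ centered at $y_0$. Over $2Q'$, the field $G$ is within $w'=Ch/K^6\ge w$ of $z+\zeta\cdot x$ plus a constant, where $|\zeta|=\zeta_0$. Since $\zeta_0r=c_1h/K^5$, Step 4 applies with $w'$ when $K$ is large. By (a), $\mu_G(3Q')\le\mu_{G_v}(3Q)+C\tilde\Delta(w)|Q|$. Therefore
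\[
\mu_{G_v}(3Q)+C\tilde\Delta(w)|Q|\ge c\zeta_0^2r^D\ge cK^{-4D-2}h^2\rho^{D-2}\ge cK^{-5D}h^D,
\]
where the last inequality uses $D\ge2$. Sum over the rough cubes of one scale, using periodicity and bounded overlap, and then over the $O(\log h)$ scales. Property (c) for $G_v$ gives \eqref{eq:B8}.

\textit{Step 6 (Iteration)}. Let $p<D-1$ be attainable. Given a small $t>0$, choose $K=h^\alpha$ as in the definition, and put $K'=h^{\alpha/7}$. For large $h$ we have $w_K\le h/(2K')^6$, and every cube that is $K'$-rough for $\psi^*$ is $2K'$-rough for $v_K(\psi^*)$. Apply \eqref{eq:B8} to each possible record and take expectations. By \eqref{eq:B3} and \eqref{eq:B4},
\[
\E N_{K'}(\psi^*)/|\Lambda|\le CK'^{5D}h^{-D}(\log h)\{E_K+\tilde\Delta(w_K)\}=O(h^{-D-p+Ct}).
\]
Thus $(p+D-1)/2$ is attainable. Iterating gives attainable exponents converging to $D-1=d-2$, and \eqref{eq:B4} completes the proof.
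\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:value}]
Put
\[
\delta=\varepsilon^\tau,\qquad\eta=\varepsilon^{1/4}\delta,\qquad h=\varepsilon^{-1/4}\delta^4,
\qquad\text{so that}\qquad r_n=\varepsilon^{(d+2)/4}\delta^{-4d}.
\]
In the rescaled coordinates, with $\sigma=\sigma(\nabla f)$, we have
\[
s_k=\min(x_k,L-x_k)\frac{\partial_kf}{\sqrt\sigma},\qquad
b_U=\sqrt\sigma\sum_k\operatorname{sgn}(x_k-L/2)U(s_k),\qquad
nA_n=2\int_\Omega\sigma.
\]
Let $\varphi$ be continuous on $(0,\infty)$, with $|\varphi|$ dominated by a nonincreasing integrable function. A change of variables and dominated convergence give
\begin{equation}\label{eq:B9}
\sum_k\int_\Omega\sigma\,\varphi(s_k)=\Bigl\{I\int_0^\infty\varphi+o(1)\Bigr\}n\varepsilon^{3/2}.
\end{equation}

Choose $M_0$ so that $U(s_k)=0$ and $q(s_k)=1$ whenever $\min(x_k,L-x_k)\ge M_0\ell/2$. Partition $[0,L]$ into $\lceil M_0/\delta\rceil$ \emph{short} intervals of length $\delta\ell$ at each end, and \emph{long} intervals of length between $\eta L$ and $2\eta L$ in the middle. A cell of the product grid is an interior, face, or edge cell if it has zero, one, or more short sides. There are $O(1/\eta)$ grid hyperplanes, and the edge cells have total volume $O(n\varepsilon)$.

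\textit{Proof of part (i)}. Let $v=f+b_U$. It equals $f$ on interior cells. Elsewhere,
\begin{equation}\label{eq:B10}
\partial_kv=\partial_kf\,\{1-U'(s_k)\}+O(\varepsilon^{3/2}).
\end{equation}
In particular $\partial_kv\asymp\varepsilon$. Proposition~\ref{prop:tension} gives $\varepsilon\Delta(h)=O(r_n)$. So for each grid vertex $p$ there is a stationary rule $u_p$ with slope $\nabla v(p)$, with $|u_p|\le C\varepsilon h$, and with gain at least $\sigma(\nabla v(p))-Cr_n$. Let $\lambda_p$ be the multilinear hat functions of the grid, and put
\[
u=(1-\vartheta)\sum_p\lambda_pu_p,\qquad
\vartheta(x)=C_1\{\delta e^{-\operatorname{dist}(x,\partial\Omega)/\ell}+\delta^2\sqrt\varepsilon\}.
\]
Along lines in direction $k$, the product rule gives, in the sense of measures,
\[
\partial_ku\ge-(1-\vartheta)\sum_p\lambda_p\partial_kv(p)-C\varepsilon h\Bigl(\sum_p|\partial_k\lambda_p|+|\partial_k\vartheta|\Bigr).
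\]
Consider the error of multilinear interpolation of $\partial_kv$, the same error for $\sigma(\nabla v)$, and the term $\varepsilon h\sum_p|\partial_k\lambda_p|$. All three are $O(\varepsilon^{3/2}\delta^2)$ on interior cells and $O(\varepsilon\delta)$ on the other cells. Also $h|\partial_k\vartheta|=o(\vartheta)$. Hence $v+u$ is monotone if $C_1$ is large. By stationarity of the $u_p$,
\[
\E\sum_{x\in\omega\cap\Omega}\xi_xu(x)\ge\int_\Omega\sigma(\nabla v)-C\varepsilon\int_\Omega\vartheta-Cnr_n,
\qquad\varepsilon\int_\Omega\vartheta=O(\delta n\varepsilon^{3/2}).
\]

Now let $g_n$ maximize $\langle\xi,g-v\rangle$ over monotone $g$ with $|g-v|\le C\varepsilon h=o(\varepsilon^{3/4})$. By Poissonization,
\[
n\E\Phi_n(g_n)\ge2\int_\Omega\sigma(\nabla v)-\int_\Omega b_U^2-o(n\varepsilon^{3/2})-Cnr_n.
\]
The edge cells contribute $O(n\varepsilon^2)$ to these integrals. Equations \eqref{eq:B9} and \eqref{eq:B10} now prove (i).\hfill$\square$

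\noindent\textit{Proof of part (ii)}.

\textit{Step 1 (Removing a thin shell)}. Let $\Omega'$ and $\Omega''$ consist of the points of $\Omega$ at distance at least $2\delta\ell$ and $\delta\ell$ from $\partial\Omega$, respectively. By Lemma~\ref{lem:crude}(iii),
\[
\langle\xi,\hat u\rangle=\langle\xi,\hat u\rangle_{\Omega'}+o(n\varepsilon^{3/2}).
\]
Cover $\Omega''$ by a grid of cubes of side $t=\log^2n$. Every such cube inside $\Omega$ contains $\{1+o(1)\}t^d$ design points. By monotonicity, $\hat u(x)\le\hat u(X_j)+C\varepsilon t$ whenever $X_j$ lies in the next cube along the diagonal. The reverse bound holds for the previous cube. Treating positive and negative parts separately, we obtain
\begin{equation}\label{eq:B11}
\int_{\Omega''}\hat u^2\le\{1+o(1)\}\|\hat u\|^2+o(n\varepsilon^{3/2}).
\end{equation}
The same comparison and Lemma~\ref{lem:crude}(ii) give $\sup_{\Omega'}|\hat u|\le b:=(\log n)^C\sqrt\varepsilon/\delta$. All $o(\cdot)$ terms in this proof are nonrandom.

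\textit{Step 2 (Fixing the values on the grid)}. Refine each grid interval into intervals of length between $h$ and $2h$. Mark the vertices of the refined grid that lie in $\Omega'$ and on a hyperplane of the original grid. A \emph{code} consists of a value $v(p)\in n^{-1}\mathbb Z\cap[-C,C]$ at each marked vertex and a number $r\in[1,n]$ that is a power of two. Its class $\mathcal G$ consists of the monotone step functions $g$ on $\Omega'$, with rational breakpoints, such that
\[
0\le g(p)-v(p)\le1/n\ \text{ for all marked }p,\qquad|g-f|\le b,\qquad\int_{\Omega'}(g-f)^2\le r.
\]
The logarithm of the number of codes is $\lessapprox\eta^{-1}(L/h)^{d-1}=nr_n\delta^3$. For a nonempty class, let $Z_{\mathcal G}=\sup_{g\in\mathcal G}\langle\xi,g-f\rangle_{\Omega'}$. This supremum can be restricted to a countable subclass, and $\E Z_{\mathcal G}\lessapprox n\varepsilon$ by Lemma~\ref{lem:crude}(i).

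We use the inequality of \citet{Bousquet02}. Let $Z$ be the supremum of $\sum_i\phi(V_i)$ over a countable class, where the $V_i$ are i.i.d., $\E\phi=0$, $|\phi|\le b'$, and $n\E\phi^2\le r$. Then
\[
\mathbb P\bigl(Z\ge\E Z+\sqrt{2x(r+2b'\E Z)}+b'x/3\bigr)\le e^{-x}\qquad(x>0).
\]
We apply it with $b'\lessapprox b$, after truncating the errors at $\log n$ and recentering them. With probability $1-O(n^{-10})$, this modification changes all $Z_{\mathcal G}$ and their means by $O(1)$. A union bound shows that, with probability $1-O(n^{-10})$, every code satisfies
\[
Z_{\mathcal G}-\E Z_{\mathcal G}\le(\log n)^C\Bigl[\{nr_n\delta^3(r+n\varepsilon^{3/2}/\delta)\}^{1/2}+nr_n\delta^3\Bigr]\le\delta^2r+\delta n\varepsilon^{3/2}+nr_n.
\]
The estimator $\hat f$ belongs to a class with $r\le1+2\int_{\Omega'}\hat u^2$.

\textit{Step 3 (The mean for a fixed code)}. For a cell $A\subseteq\Omega'$ define, at its center,
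\[
J_k^A=\frac{\sigma}{d\,\partial_kf}\,q(s_k)\prod_{j\ne k}q(s_j)^{-1/(d-1)}.
\]
Then $\prod_kJ_k^A=(c_*/d)^d$ and $J_k^A\le C/\delta$. Put $J^A=0$ for the other cells.

On each facet of the refined grid that lies in an original hyperplane, let $\overline g$ be $1/n$ plus the coded value at the top corner, and let $\underline g$ be the coded value at the bottom corner. Every $g\in\mathcal G$ lies between these functions there. Telescoping along diagonals gives $\int(\overline g-\underline g)\le ChL^{d-2}$ on each hyperplane. Replacing $\overline g$ and $\underline g$ by a member of $\mathcal G$ in Lemma~\ref{lem:box}, in all cells, therefore costs at most $ChL^{d-2}/(\delta\eta)=C\delta^2n\varepsilon^{3/2}$. By Poissonization and that lemma, every $g\in\mathcal G$ satisfies
\[
\E Z_{\mathcal G}\le\sum_{A\subseteq\Omega'}\sum_kJ_k^A\Bigl(\int_{A_k^+}g-\int_{A_k^-}g\Bigr)+o(n\varepsilon^{3/2}).
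\]
This is a nonrandom inequality, so it may be used with $g=\hat f$ and the class containing it. For a face $F$ orthogonal to the $k$th axis, with cell $A$ below and $A'$ above, put $j_F=J_k^A-J_k^{A'}$. Combining the three steps gives
\begin{equation}\label{eq:B12}
\langle\xi,\hat u\rangle\le\sum_AJ^A\cdot\int_A\nabla f+\sum_Fj_F\int_F\hat u+2\delta^2\int_{\Omega'}\hat u^2+o(n\varepsilon^{3/2})+nr_n.
\end{equation}

\textit{Step 4 (Evaluation)}. On an interior cell, $J^A$ is the gradient of the homogeneous function $\sigma(\cdot)$ at the central value of $\nabla f$. Hence $J^A\cdot\nabla f=\sigma+O(\varepsilon\eta^2)$ there. On a face cell in $\Omega'$ that is short in direction $k$,
\[
J^A\cdot\nabla f=\sigma\,\{1+W(q(s_k))/2\}\{1+O(\eta)\},
\]
with $s_k$ evaluated at the center. Edge cells contribute $O(n\varepsilon^2/\delta)$, and $\int_{\Omega\setminus\Omega'}\sigma=O(\delta n\varepsilon^{3/2})$. Since $W(q(s))=O(s^{-1/(d-1)})$, the Riemann sums converge as in \eqref{eq:B9}, and
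\begin{equation}\label{eq:B13}
2\sum_AJ^A\cdot\int_A\nabla f=nA_n+\Bigl\{I\int_0^\infty W(q)+o(1)\Bigr\}n\varepsilon^{3/2}.
\end{equation}

Let $P_F$ be the product $\prod_{j\ne k}q(s_j)^{-1/(d-1)}$ at the center of a face $F\subseteq\Omega'$. It is at most $C/\delta$, and it equals one outside a fraction $O(\sqrt\varepsilon)$ of each hyperplane. We have $|j_F|\le C\delta P_F$ if the hyperplane separates two short intervals, and $|j_F|\le C\eta P_F$ otherwise. Thus $\sum_F|j_F||F|\le CL^{d-1}$.

Let $F^\sharp\subseteq\Omega''$ be the slab of thickness $\delta\ell$ adjacent to $F$, taken above $F$ if $j_F>0$ and below it otherwise. Put $u^*=\sum_Fj_F(\delta\ell)^{-1}\ind_{F^\sharp}$. Monotonicity of $\hat f$ gives
\[
\sum_Fj_F\int_F\hat u\le\int_{\Omega''}u^*\hat u+C\varepsilon\delta\ell L^{d-1}=\int_{\Omega''}u^*\hat u+o(n\varepsilon^{3/2}).
\]
The part of $u^*$ coming from hyperplanes next to a long interval has squared $L^2$ norm $O(\eta\delta^{-3}n\varepsilon^{3/2})$. The remaining part has squared norm $O(n\varepsilon^2/\delta^2)$ on the edge cells. On a face cell that is short in direction $k$ it equals $\pm\sqrt\sigma\,q'(s_k)/d+o(\sqrt\varepsilon)$, except in the two outermost layers of cells, where it is $O(\sqrt\varepsilon)$. By \eqref{eq:B9},
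\[
\int(u^*)^2=\Bigl\{I\int_0^\infty(q'/d)^2+o(1)\Bigr\}n\varepsilon^{3/2}.
\]
Finally, \eqref{eq:B11} and completing the square give
\[
2\int_{\Omega''}u^*\hat u+4\delta^2\int_{\Omega'}\hat u^2-\|\hat u\|^2\le\{1+o(1)\}\int(u^*)^2+o(n\varepsilon^{3/2}).
\]
Together with \eqref{eq:B12} and \eqref{eq:B13}, this proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:risk}]
By \eqref{eq:proj} and Proposition~\ref{prop:value}, all admissible $U$ and $q$ satisfy
\begin{equation}\label{eq:B14}
\E\|\hat u-b_U\|^2\le\bigl[2\{\mathcal D(q)-\mathcal P(U)\}I+o(1)\bigr]n\varepsilon^{3/2}+Cnr_n.
\end{equation}

\textit{Proof of part (i)}. From $W(q_*)=(q_*'/d)^2=U_*^2$ we get $\mathcal D(q_*)=2\kappa_d$. Differentiation gives $U_*'=\frac d2W'(q_*)=1-q_*^{-d/(d-1)}$, so $(1-U_*')^{1/d}=q_*^{-1/(d-1)}$. Since $q_*U_*$ vanishes at zero and at infinity, integration by parts yields
\[
\kappa_d=\frac1d\int U_*q_*'=\frac1d\int\bigl(q_*^{-1/(d-1)}-q_*\bigr).
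\]
The identity $2(q^{-1/(d-1)}-1)-W(q)=\frac2d(q^{-1/(d-1)}-q)$ now shows that $\mathcal P(U_*)=2\kappa_d$.

Approximate $-U_*'$ by an increasing sequence of nonnegative smooth functions with compact support in $(0,\infty)$. By monotone convergence, this gives admissible $U\le U_*$ with $\mathcal P(U)\to2\kappa_d$ and $\int(U-U_*)^2\to0$. Next, replace $q_*$ by its chord on $[0,t]$, join it linearly to $1$ on $[1/t,1/t+1]$, and smooth the corners. On $[0,t]$ the chord has no larger Dirichlet integral than $q_*$, and its $W$-integral is at most $C\int_0^tq_*^{-1/(d-1)}$. Letting $t\to0$ therefore gives admissible $q$ with $\mathcal D(q)\to2\kappa_d$.

By \eqref{eq:B9},
\[
\E\|b_{U_*}-b_U\|^2=\Bigl\{I\int(U_*-U)^2+o(1)\Bigr\}n\varepsilon^{3/2}.
\]
Here the cross terms between different coordinates are $O(n\varepsilon^2)$, because $U_*$ is decreasing and integrable. Since $r_n=o(\varepsilon^{3/2})$ for $d\ge5$, equation \eqref{eq:B14} gives the first claim. The last display with $U=0$ then gives the second.\hfill$\square$

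\noindent\textit{Proof of part (ii)}. The upper bound follows from \eqref{eq:B14}, because $\tau$ is arbitrary. For the lower bound, let $\Gamma=\{x\in\Omega:x_1\ge L-\ell\}$, which has volume $n\sqrt\varepsilon$. Let $a=\min_{k,x}\partial_kf_0(x)$, and put $\nu=\varepsilon(K,a,\dots,a)$ with $K=(\log n)^{C_2}$. Fix $h_0$ with $S(h_0)>0$. Let $u$ maximize $\langle\xi,u\rangle_\Gamma$ subject to $|u|\le\bar\nu h_0$ and monotonicity of $\nu\cdot x+u$. By Poissonization,
\[
\E\langle\xi,u\rangle_\Gamma\ge cK^{1/d}n\varepsilon^{3/2}.
\]

The function $g=f+u+\bar\nu h_0+(K-a)\varepsilon(x_1-L+\ell)$ is monotone on $\Gamma$, and $0\le g-f\le CK\sqrt\varepsilon$ there. Put $\phi=(g-\hat f)_+\ind_\Gamma$. Since $\Gamma$ is an upper set in $\Omega$, the function $\hat f+\phi$ is monotone. Optimality of $\hat f$ therefore gives
\[
\langle\hat u,\phi\rangle\ge\langle\xi,\phi\rangle=\langle\xi,g-f\rangle_\Gamma-\langle\xi,\min(g,\hat f)-f\rangle_\Gamma.
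\]
We have $|\min(g,\hat f)-f|\le|\hat u|$. By Lemma~\ref{lem:crude}(iii), the last inner product is $\lessapprox n\varepsilon^{3/2}$, with constants that do not depend on $C_2$. For large $C_2$ it follows that $\E\langle\hat u,\phi\rangle\ge n\varepsilon^{3/2}$. On the other hand, $\phi\le(|\hat u|+CK\sqrt\varepsilon)\ind_\Gamma$. The Cauchy--Schwarz inequality yields
\[
\varepsilon^{3/2}\le R_n+CK\varepsilon^{3/4}R_n^{1/2}.
\]
Hence $R_n\ge c\varepsilon^{3/2}/K^2=n^{-3/8+o(1)}$.
\end{proof}

\end{document}
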